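# The recursion formula for operator product expansion coefficients beyond perturbation theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Holland and Hollands expressed the coupling constant derivative of every operator product expansion (OPE) coefficient of $\varphi^4$ theory through other OPE coefficients. They proved their formula order by order in perturbation theory and conjectured that it is exact. We prove it non-perturbatively for the continuum $\varphi^4$ models in two and three dimensions, for all composite fields and any number of points. It holds at every coupling on a torus, and throughout the massive phase in infinite volume. For this purpose we construct all composite fields of these models and establish their OPE, to all orders in the distance and at arbitrary coupling. We also show that, on a torus, the formula and the values at zero coupling do not determine the coefficients uniquely. The main tool is an estimate, derived from the infrared bound, by which truncated perturbative solutions of the renormalization group flow equation approximate the exact ones to any inverse power of the scale.

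## 1 Introduction

The operator product expansion [1, 2] replaces a product of local fields at nearby points by a series of single fields,
$$\mathcal O_{A_1}(x_1)\cdots\mathcal O_{A_N}(x_N)\sim\sum_B\mathcal C^B_{A_1\dots A_N}(x_1,\dots,x_N)\,\mathcal O_B(x_N),\tag{1}$$
with coefficients that do not depend on the state. For massive $\varphi^4$ theory in four dimensions, Holland and Hollands [3] showed that the derivative of each coefficient with respect to the coupling $g$ is an integral over other coefficients. Their formula has been extended to massless fields [4], gauge theories [5], and curved and Lorentzian spacetimes [6, 7]; see [8] for a review. For interacting fields these results concern formal power series. It was conjectured in [3] that the formula holds beyond perturbation theory. It was also suggested there that, as a differential equation in $g$, it might have a unique solution.

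In four dimensions the continuum limits of the lattice model are Gaussian [9], so they provide no interacting theory in which to test the conjecture. In two and three dimensions the interacting model exists [10–13], and there we prove it.

By a *scheme* we mean a list of normalization conditions for the composite fields, such as the BPHZ conditions used in [3]. It is *regular up to dimension $D$* if the conditions on the fields of dimension at most $D$ have a unique solution (Definition 2). Our main result is the following.

**Theorem 1 (OPE deformation at finite coupling).** *Let $d\in\{2,3\}$ and $g_*>0$. Consider the continuum $\varphi^4_d$ model for $0\le g\le g_*$, either on a torus or on $\mathbb R^d$ in the massive phase. At all couplings where the scheme is regular up to dimension $\max([A_1],\dots,[A_N],[B])$, the OPE coefficients are continuously differentiable in $g$, and*
$$\begin{aligned}\partial_g\mathcal C^B_{A_1\dots A_N}(x_1,\dots,x_N)=-\int d^dy\,\Big[&\mathcal C^B_{\mathfrak LA_1\dots A_N}(y,x_1,\dots,x_N)\\&-\sum_{i=1}^N\sum_{[C]\le[A_i]}\mathcal C^C_{\mathfrak LA_i}(y,x_i)\,\mathcal C^B_{A_1\dots A_{i-1}CA_{i+1}\dots A_N}(x_1,\dots,x_N)\\&-\sum_{[C]<[B]}\mathcal C^C_{A_1\dots A_N}(x_1,\dots,x_N)\,\mathcal C^B_{\mathfrak LC}(y,x_N)\Big].\end{aligned}\tag{2}$$
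*Here $\mathfrak L$ is the interaction field, and the integral converges absolutely. Moreover:*

*(a) There is a scheme that is regular in all dimensions for all $g\in[0,g_*]$.*

*(b) On $\mathbb R^d$, the BPHZ scheme is regular up to any given dimension on a relatively open set of couplings containing $0$. At $g=0$ it gives the coefficients of Wick's theorem.*

The solutions of (2) obtained in this way do give the short distance expansion of the theory.

**Theorem 2 (OPE).** *Let the scheme be regular at $g$ up to dimension $\max(D,[A_1],\dots,[A_N])$. Let $x_i=x_N+\epsilon u_i$, where $u$ ranges over a compact set of configurations of distinct points with $u_N=0$. Put $\Sigma=\sum_i[A_i]$. In every state at coupling $g$, and for every $\delta>0$,*
$$\Big\langle\Big(\prod_i\mathcal O_{A_i}(x_i)-\sum_{[B]\le D}\mathcal C^B_{A_1\dots A_N}\mathcal O_B(x_N)\Big)X'Y\Big\rangle=O(\epsilon^{D+\frac12-\Sigma-\delta}),\qquad\mathcal C^B_{A_1\dots A_N}=O(\epsilon^{[B]-\Sigma-\delta}).\tag{3}$$
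*Here $X'$ is any product of composite fields at other fixed points, and $Y$ is any polynomial in band-limited smearings of the basic field.*

**Theorem 3 (Non-uniqueness).** *On a torus there are $g_1>0$ and two different families of coefficients that satisfy (2) and (3) for all labels and all $g\in[0,g_1]$, with the same $\mathfrak L$ and the same values at $g=0$.*

Some comments are in order.

**Range of couplings.** On a torus there is no restriction on $g_*$ or on the bare mass. By Theorem 2 the coefficients obtained there also give the OPE in infinite volume, including for critical models and models with broken symmetry.

**Perturbative content.** To any fixed order in $\epsilon$, and up to a linear redefinition of the fields, the exact coefficients are polynomials in $g$ (Corollary 1).

**The interaction field.** Our $g$ is the bare coupling. Hence $\mathfrak L$ is a $g$-dependent linear combination of the fields of dimension at most $[\varphi^4]$, whereas in [3] it is proportional to $\varphi^4$.

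**What is not proved.** We do not show that the BPHZ scheme is regular at every coupling, or in all dimensions at one $g>0$. We make no claim about convergence of (1), or about the continuum theory in $d=4$.

Earlier non-perturbative work includes short distance estimates for $\varphi^4_3$ [14] and $\varphi^4_2$ [15], and the singular terms of certain OPEs in the sine-Gordon model [16]. Bostelmann [17] derived an asymptotic OPE from a phase space condition, using dual bases of functionals as we do. The closest work to our construction of composite fields is that of Gubinelli and Paulovics [18], who obtain composite observables of the sine-Gordon model from approximate solutions of flow equations. To our knowledge, neither (2) nor an all-order OPE was known for the non-perturbative $\varphi^4_3$ model.

Our perturbative estimates follow Polchinski [19] and Keller and Kopper [20]. The idea of truncating the flow of the force and controlling the remainder separately comes from Duch [21] and Gubinelli and Meyer [22]; see also [23]. We control this remainder at all couplings by means of the infrared bound [24].

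Section 2 constructs the fields and proves Theorem 2. Section 3 proves Theorem 1, and Section 4 proves Theorem 3. The bounds used in these sections are derived in the appendices.

**Notation and conventions.** A label $A$ stands for a monomial $\varphi^A=\partial^{w_1}\varphi\cdots\partial^{w_n}\varphi$, with $n_A=n$ factors and dimension
$$[A]=n/2+|w_1|+\dots+|w_n|.$$
This is the canonical dimension for $d=3$. We use it also for $d=2$, so that the sums in (2) are finite. The empty label is $\mathbb 1$, and $\mathcal N_A^{-1}$ is the product of the factorials of the multiplicities of the $w_j$.

On a lattice, $\int dx$ means $a^d\sum_x$. We write $(\cdot,\cdot)$ for the $L^2$ product, $\nabla_z=\delta/\delta\varphi(z)$, and $\|\cdot\|_m$ for the $L^m$ norm of a random variable. Semicolons denote cumulants. Constants in $\lesssim$ are independent of the lattice, the scales and $g\in[0,g_*]$. The exponent $\delta>0$ may be taken arbitrarily small and $t$ arbitrarily large; both may change from line to line.

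## 2 The flow equation framework at finite coupling

### 2.1 The model

Consider the lattice torus $a\mathbb Z^d/\ell\mathbb Z^d$, with $a\le1\le\ell$ and $\ell/a$ even. Put
$$\Omega(p)=1+4a^{-2}\sum_\mu\sin^2(ap_\mu/2),\qquad\Gamma=1/\Omega.$$
For $a=0$ we set $\Omega=1+p^2$. The model is the Gaussian measure of covariance $\Gamma$, reweighted by $\exp(-\int U(\phi_x)\,dx)$, where
$$U(\phi)=\frac g{4!}\phi^4+\frac12(g\nu_1+g^2\nu_2)\phi^2,\qquad\nu_1=b-\tfrac12\Gamma(x=0),\qquad\nu_2=\tfrac16\int\Gamma(x)^3dx.\tag{4}$$
The counterterms are computed on the infinite lattice. The fixed number $b\in\mathbb R$ is arbitrary, so every value of the renormalized mass occurs.

Fix a smooth non-increasing function $k$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Put $k_\Lambda=k(\Omega/\Lambda^2)$ and $\Gamma^\Lambda=k_\Lambda\Gamma$. A dot denotes $\partial_\Lambda$. Then $\Gamma^1=0$, and $\Gamma^{\Lambda_0}=\Gamma$ for $\Lambda_0=(2\max\Omega)^{1/2}$.

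Let $(\varphi_\Lambda)_{1\le\Lambda\le\Lambda_0}$ be the Gaussian process with independent increments and covariance $\Gamma^\Lambda$, and let $\mathcal F_\Lambda$ be its filtration. Set $\phi=\varphi_{\Lambda_0}$, reweight as above, and call the resulting expectation $\mathbb E$. Since the weight depends only on $\phi$,
$$\varphi_\Lambda=k_\Lambda\phi+\xi_\Lambda,\tag{5}$$
where $\xi$ is Gaussian and independent of $\phi$. The covariance of $\xi_\Lambda$ and $\xi_{\Lambda'}$ is $k_\Lambda(1-k_{\Lambda'})\Gamma$ for $\Lambda\le\Lambda'$.

Let $\mathcal Y$ be the algebra generated by the variables $\phi(v)$, where $v$ is a periodized Schwartz function with compactly supported Fourier transform. Each $Y\in\mathcal Y$ is $\mathcal F_\Lambda$-measurable for large $\Lambda$. Constants below may depend on the band limit of $Y$. We also fix an even Schwartz function $f\ge0$ with $\int f=1$ and $\hat f$ supported in $|p|\le\frac12$, and put $\psi=f*\phi$.

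### 2.2 Formal insertions

A *polynomial* $P$ is a finite family of smooth symmetric kernels $P^{(n)}(p_1,\dots,p_n)$, periodic under the dual lattice if $a>0$. It defines
$$P(x;\varphi)=\sum_n\int_{p_1,\dots,p_n}P^{(n)}(p)\prod_je^{ip_jx}\hat\varphi(p_j).$$
Let $\mathcal D^BP$ be the coefficient of $\varphi^B$ in the Taylor series of the kernels at $p=0$. Put $T_EP=\sum_{[B]\le E}(\mathcal D^BP)\varphi^B$ and
$$\|P\|_{\Lambda,s}=\max_{n,\,|w|\le s}\Lambda^{n/2+|w|}\sup_{|p_j|\le2\Lambda}|\partial^wP^{(n)}(p)|.\tag{6}$$

A *formal insertion* is a formal series $G=\sum_rg^rG_r^\Lambda$ of polynomials, with $\deg G_r-2r$ bounded above, that solves
$$\partial_\Lambda G=-\Delta_\Lambda G+(\nabla G,\dot\Gamma^\Lambda F),\qquad\Delta_\Lambda=\tfrac12(\nabla,\dot\Gamma^\Lambda\nabla).\tag{7}$$
The loop integral in $\Delta_\Lambda$ is always that of infinite volume. For $a>0$, the *force* $F=\sum_{j\ge1}g^jF_j$ is the solution of (7) with $G=F$ and $F^{\Lambda_0}=U'$. It has $\deg F_j\le2j+1$. We say that $G$ has *dimension* $D$ if $\|G_r^\Lambda\|_{\Lambda,s}\lesssim\Lambda^{D-r+\delta}$ for all $r$ and $s$.

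**Bound 1.**

*(i) The force has dimension $5/2$, uniformly in $a$. The formal insertion $I$ with $I^{\Lambda_0}=\partial_gU+$ a suitable constant has dimension $2$, uniformly in $a$. Both converge as $a\to0$. The limit of $F$ defines (7) for $a=0$.*

*(ii) For $a=0$ and each $A$, there is a unique formal insertion $\mathcal Q_A$ of dimension $[A]$ with $T_{[A]-r}\mathcal Q^1_{A,r}=\delta_{r0}\varphi^A$. The limit of $I$ is a linear combination of the $g^r\mathcal Q_C$ with $r+[C]\le2$.*

*(iii) Let $G$ be a formal insertion on $[1,\Lambda_1]$. Let $D\in\frac12\mathbb Z$, $D<\beta<D+\frac12$ and $s\ge D+1$. Then*
$$\|G_r^\Lambda\|_{\Lambda,s}\lesssim\Lambda^{\beta-r+\delta}\max_{j\le r}\Big(\Lambda_1^{j-\beta}\|(1-T_{D-j})G_j^{\Lambda_1}\|_{\Lambda_1,s}+\|T_{D-j}G^1_j\|_{1,s}\Big).\tag{8}$$

The proof is in Appendix A. Note that $\mathcal Q_{A,0}^\Lambda$ is $\varphi^A$, Wick ordered with respect to $\Gamma^\Lambda$.

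### 2.3 Insertions at finite coupling

Fix an order $K\ge6$ and write $G^{[\Lambda]}=\sum_{r\le K}g^rG^\Lambda_r$. We denote by $G^{[\Lambda]}(x)$ its value at $(x;\varphi_\Lambda)$. The next two bounds are proved in Appendix B. They require no smallness of $g$.

**Bound 2.** *There is a constant $\Lambda_*\ge2$ such that, for $\Lambda_*\le\Lambda\le\Lambda_0$ and all $m<\infty$, the remainder $R^\Lambda(x)=\mathbb E[U'(\phi_x)\,|\,\mathcal F_\Lambda]-F^{[\Lambda]}(x)$ and the field satisfy*
$$\|R^\Lambda(x)\|_m\lesssim\Lambda^{2-K/2},\qquad\|\varphi_\Lambda(x)\|_m\lesssim\Lambda^{1/2}.\tag{9}$$
*Moreover $\|P(x;\varphi_\Lambda)\|_m\lesssim\|P\|_{\Lambda,s}$ when $s$ is large in terms of $\deg P$.*

A *state* $\langle\cdot\rangle$ at coupling $g$ is any limit of the expectations of such polynomials along a sequence with $a\to0$ and $\ell$ tending to a limit in $[1,\infty]$. By Bound 2, every such sequence has a convergent subsequence. We do not need uniqueness of the limit.

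**Bound 3.** *Let $G_1,\dots,G_N$ be formal insertions on $[\Lambda_1,\Lambda_2]$, with $\Lambda_1\ge\Lambda_*$ and $\|G_{i,r}^\Lambda\|_{\Lambda,s}\le h_i\Lambda^{\beta_i-r/2}$ for $r\le K$. Let $X^{[\Lambda]}=\prod_iG_i^{[\Lambda]}(x_i)$, where the points have mutual distances at least $\varrho$. If $s$ is large in terms of $K$, $t$ and the degrees, then for $\mathcal F_{\Lambda_1}$-measurable $Y$,*
$$\big|\mathbb E[(X^{[\Lambda_2]}-X^{[\Lambda_1]})Y]\big|\lesssim\|Y\|_2\prod_ih_i\int_{\Lambda_1}^{\Lambda_2}\Lambda^{\sum\beta_i}\big(\Lambda^{-K/2}+(\Lambda\varrho)^{-t}\big)\frac{d\Lambda}\Lambda.\tag{10}$$
*The term containing $\varrho$ is absent if $N=1$. For insertions with $a=0$ and polynomial $Y$, the same estimate holds in every state.*

**Definition 1 (Reference fields).** For $X=\prod_i\mathcal Q_{A_i}(x_i)$ at distinct points and $K$ large, put
$$\langle XY\rangle=\lim_{\Lambda\to\infty}\langle X^{[\Lambda]}Y\rangle.$$
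The interaction field is $\mathfrak L=I-\langle I\rangle$.

The limit exists by (10), and it is independent of $K$ by Bounds 1 and 2. More precisely, for any fixed $\eta\in(0,1)$ and $\mathcal F_\Lambda$-measurable polynomial $Y$,
$$|\langle XY\rangle-\langle X^{[\Lambda]}Y\rangle|\lesssim\|Y\|_2\,\Lambda^{-t}\qquad\text{if }\Lambda\varrho\ge\Lambda^\eta.\tag{11}$$
The order $K$ needed here depends on $t$ and the labels, but not on $\eta$.

### 2.4 The reference state

To normalize the fields we fix a sequence of lattices with $a\to0$. Either $\ell$ is fixed, or $\ell\to\infty$ and the model is in the *massive phase*. The latter means that $S_2(x)=\mathbb E\,\phi_0\phi_x$ satisfies
$$\int(1+|x|)^tS_2(x)\,dx\lesssim1\quad\text{for every }t,\tag{M}$$
uniformly along the sequence and in $g\le g_*$. For small $g_*$ this follows from the mass gap proved in [12], if $\ell$ grows fast enough. The following consequence of (M) is proved in Appendix B.

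**Bound 4.** *Assume (M). Split a finite set of factors into two groups at distance $L$.*

*(i) If the factors are $P_j(z_j;\varphi_{\Lambda_j})$, with $\Lambda_j\le\Lambda$ and $\|P_j\|_{\Lambda_j,s}\lesssim\Lambda^\beta$ for all $s$, then the covariance of the two products is $\lesssim\Lambda^c(1+L)^{-t}$. This holds on the lattices and in the limit.*

*(ii) If the factors are reference fields at mutual distances at least $\varrho$, with $\varrho\le1$, together with translates of fixed elements of $\mathcal Y$, then the covariance is $\lesssim\varrho^{-c}(1+L)^{-t}$. Cumulants of such factors obey the same bound, with $L$ the diameter of the configuration. An entry of the cumulant may be a product of factors within a bounded region.*

*In both cases $c$ is independent of $t$.*

**Lemma 1.** *Along a subsequence, the states converge for all $g\in[0,g_*]$ simultaneously. If $Z$ is a product of $g$-independent polynomials in $\varphi_\Lambda$, then $\langle Z\rangle$ is $C^1$ in $g$, and $\partial_g\langle Z\rangle=-\int dy\,\langle Z\,\mathfrak L(y)\rangle$.*

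*Proof.* On the lattice, $\partial_g\mathbb EZ=-\int dy\,\mathbb E[Z;I^{[\Lambda_0]}(y)]$. By Bound 3, for $\Lambda\le\Lambda'\le\Lambda_0$ and large $K$,
$$\big|\mathbb E[Z;I^{[\Lambda_0]}(y)]-\mathbb E[Z;I^{[\Lambda']}(y)]\big|\lesssim\|Z\|_2\,\Lambda'^{\,3-K/2}.\tag{12}$$
Taking $\Lambda'=\Lambda$ shows that the integrand is uniformly bounded. Under (M), take $\Lambda'=\min(|y|,\Lambda_0)$ for large $|y|$. Bound 4(i) then shows that the integrand is $O(|y|^{-t})$.

Thus $\mathbb EZ$ is uniformly Lipschitz in $g$. The Arzelà–Ascoli theorem, applied to the functions $\mathbb E\prod_j(k_\Lambda\phi)(y_j)$ of $(g,y_1,\dots,y_n)$, gives the subsequence. By (12) the integrand converges to $\langle Z\,\mathfrak L(y)\rangle$, which is continuous in $(g,y)$. Dominated convergence completes the proof. ∎

We call this family of states the *reference state*. By (11), its expectations of products of fields are continuous in $g$.

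### 2.5 Short distance expansion

**Proposition 1.** *Let $D\in\frac12\mathbb N_0$, and let $X'$ be a product of reference fields at fixed points different from $x$. Take $K$ large in terms of $D$ and the labels in $X'$. For every polynomial $P$ of bounded degree and every large $\Lambda_1$ there are numbers $c^C$, $[C]\le D$, such that in every state*
$$\Big|\langle P(x;\varphi_{\Lambda_1})X'^{[\Lambda_1]}Y\rangle-\sum_{[C]\le D}c^C\langle\mathcal Q_C(x)X'Y\rangle\Big|\lesssim\|Y\|_2\|P\|_{\Lambda_1,s}\,\Lambda_1^{-D-\frac12+\delta},\tag{13}$$
*and $|c^C|\lesssim\|P\|_{\Lambda_1,s}\Lambda_1^{-[C]+\delta}$. The index $s$ is independent of $\delta$. The $c^C$ depend only on $P$, $\Lambda_1$ and $g$. They are linear in $P$ and polynomial in $g$ of degree at most $D$.*

*Proof.* Normalize $\|P\|_{\Lambda_1,s}=1$. Let $G$ be the formal insertion on $[1,\Lambda_1]$ with $G^{\Lambda_1}=P$. For $E=-\frac12,0,\frac12,\dots,D$ we construct
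$$H=G-\sum_{r+[C]\le E}c^{r,C}g^r\mathcal Q_C$$
such that $|c^{r,C}|\lesssim\Lambda_1^{-r-[C]+\delta}$, $T_{E-r}H_r^1=0$, and
$$\|H_r^\Lambda\|_{\Lambda,s}\lesssim\Lambda_1^\delta(\Lambda/\Lambda_1)^{E+\frac12}\Lambda^{-r}.\tag{14}$$
For $E=-\frac12$ this is (8) with $\beta=-\delta$.

Suppose $H$ has been constructed for $E-\frac12$. For $r+[C]=E$ put $c^{r,C}=\mathcal D^CH_r^1$, which has the required size by (14). Subtract the corresponding terms. By the normalization of $\mathcal Q_C$, the new $H$ satisfies $T_{E-r}H^1_r=0$. By Bound 1(ii) it also satisfies $\|H_r^{\Lambda_1}\|_{\Lambda_1,s}\lesssim\Lambda_1^{\delta-r}$. Now (8), with $D=E$ and $\beta=E+\frac12-\delta$, gives (14).

Take $E=D$. Apply Bound 3 to $H^{[\Lambda]}(x)X'^{[\Lambda]}$ between $\Lambda_1$ and a fixed scale at which $Y$ is measurable. The integral in (10) is bounded for large $K$ and $t$. Hence
$$|\langle H^{[\Lambda_1]}(x)X'^{[\Lambda_1]}Y\rangle|\lesssim\|Y\|_2\Lambda_1^{-D-\frac12+\delta}.$$
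Use (11) in the terms containing $\mathcal Q_C$, and put $c^C=\sum_rc^{r,C}g^r$. ∎

For $D=0$, the number $c^{\mathbb 1}$ is the Gaussian expectation of $P$ with covariance $\Gamma^{\Lambda_1}$.

**Corollary 1.** *Let $X=\prod_i\mathcal Q_{A_i}(x_i)$, with points as in Theorem 2. Given $D$, $\delta$ and finitely many products $X'$, there are state independent coefficients $c^C=O(\epsilon^{[C]-\Sigma-\delta})$ such that*
$$\Big|\Big\langle\Big(X-\sum_{[C]\le D}c^C\mathcal Q_C(x_N)\Big)X'Y\Big\rangle\Big|\lesssim\|Y\|_2\,\epsilon^{D+\frac12-\Sigma-\delta}.\tag{15}$$
*They are continuous in $(\epsilon,u)$ and polynomial in $g$ of bounded degree.*

*Proof.* Put $\Lambda_1=\epsilon^{-1-\eta}$. By (11) we may replace $XX'$ by $X^{[\Lambda_1]}X'^{[\Lambda_1]}$, with $K$ independent of $\eta$. Regard $X^{[\Lambda_1]}$ as a single polynomial based at $x_N$. Its kernels contain factors $e^{ip(x_i-x_N)}$, so its norm is $\lesssim\Lambda_1^{\Sigma+\delta}(\Lambda_1\epsilon)^s$. Apply Proposition 1. Since $s$ does not depend on $\eta$, we may choose $\eta$ small afterwards. ∎

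### 2.6 OPE coefficients

A *scheme* is a family of linear functionals $\omega^B$ on products of fields, defined in the reference state, with $\omega^{\mathbb 1}=\langle\cdot\rangle$. We consider two kinds.

- In a *local scheme*, $\omega^B(X)=\langle XY^B\rangle$ with $Y^B\in\mathcal Y$ independent of $g$.
- In the *BPHZ scheme* on $\mathbb R^d$,
$$\omega^B(X)=\mathcal N_B\int dz\prod_jJ_{w_j}(z_j)\,\langle X;\psi(z_1);\dots;\psi(z_n)\rangle,\tag{16}$$
where $J_w$ is the polynomial with $f*J_w=\Omega\,(y^w/w!)$. The integral converges by Bound 4.

The number (16) is the coefficient of $\prod_jv_{w_j}$ in the formal series $\langle Xe^{\phi(\Omega v)}\rangle/\langle e^{\phi(\Omega v)}\rangle$, where $v(y)=\sum_wv_wy^w/w!$. After a shift of the Gaussian measure, this quotient is the amputated Green's function of $X$ in the background $v$. So (16) extracts the zero momentum Taylor coefficients used in [3].

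**Definition 2 (OPE coefficients).** Let $\mathsf M_E=(\omega^B(\mathcal Q_C(0)))_{[B],[C]\le E}$. The scheme is *regular up to dimension $D$* if $\mathsf M_E$ is invertible for all $E\le D$. For $[A]\le D$, the field $\mathcal O_A$ is then the unique combination of the $\mathcal Q_C$ with $[C]\le[A]$ that satisfies
$$\omega^B(\mathcal O_A(0))=\delta^B_A\qquad\text{for }[B]\le[A].\tag{17}$$
Following [3], we put recursively
$$\sigma^B=\omega^B-\sum_{[C]<[B]}\omega^B(\mathcal O_C(0))\,\sigma^C,\qquad\mathcal C^B_{A_1\dots A_N}(x_1,\dots,x_N)=\sigma^B\Big(\prod_i\mathcal O_{A_i}(x_i-x_N)\Big).\tag{18}$$
An index $\mathfrak L$ denotes insertion of the field $\mathfrak L$.

Induction on $[B]$ gives $\sigma^B(\mathcal O_C(0))=\delta^B_C$ for all $B$ and $C$.

*Proof of Theorem 2.* Take $x_N=0$. We first check that every $\omega^B$ obeys the estimate (15). For a local scheme this is (15) itself. For the BPHZ scheme, the cumulant of the remainder with $\psi(z_1),\dots,\psi(z_n)$ has two bounds. By (15) it is $O(\epsilon^{D+1/2-\Sigma-\delta})$, uniformly in $z$. By Bound 4 it is $O(\epsilon^{-c}(1+|z|)^{-t})$. Take a geometric mean with small weight on the second bound, and then take $t$ large. The result is integrable in (16) and only changes $\delta$.

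Now rewrite (15) in the basis $\mathcal O_C$. The change of basis respects the filtration by dimension, so the bounds are preserved. Choose the $c^C$ to serve both for the given $X'$ and for $X'=1$. Applying $\sigma^B$ in the case $X'=1$ gives
$$\mathcal C^B_{A_1\dots A_N}-c^B=O(\epsilon^{D+1/2-\Sigma-\delta}).$$
Both claims follow. ∎

**Proposition 2.** *Suppose that the $\omega^B$ with $[B]<D$ are given, that their values on reference fields are continuous in $g$, and that $\mathsf M_{D-1/2}$ is invertible on $[0,g_*]$. There are $Y^B\in\mathcal Y$, $[B]=D$, depending only on a scale $\Lambda$, such that $\mathsf M_D$ is invertible on $[0,g_*]$ for all large $\Lambda$.*

*Proof.* Choose real $u_w$ with $\hat u_w\in C_c^\infty(|p|<\frac12)$ and $\partial^vu_w(0)=\delta_{vw}$ for $|v|\le D$. Put $f_w=\Lambda^{-|w|}u_w(\Lambda\,\cdot)$ and
$$Y^B=\mathcal N_B:\!\phi(\Omega f_{w_1})\cdots\phi(\Omega f_{w_n})\!:,$$
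with Wick ordering relative to $\Gamma$. This variable is $\mathcal F_\Lambda$-measurable. On a torus, periodization changes the expressions below by $O(\Lambda^{-t})$.

Use (11), integrate by parts $n$ times on the lattice, and replace $U'$ by $F^{[\Lambda]}$ using (9). For large $K$ this gives
$$\omega^B(\mathcal Q_C(0))=\mathcal N_B\big\langle W_{w_1}\cdots W_{w_n}\mathcal Q_C^{[\Lambda]}(0)\big\rangle+O(\Lambda^{-t}),\qquad W_w=(f_w,\nabla)-(f_w,F^{[\Lambda]}).$$
In the norm (6), the first part of $W_w$ costs a factor $\Lambda^{-1/2-|w|}$. The second costs $\Lambda^{-1/2-|w|}\Lambda^{2-d+\delta}$. The matrix element is therefore $O(\Lambda^{[C]-D+\delta})$.

Let $[C]=D$. Up to $O(\Lambda^{-1/2+\delta})$, we may replace $\mathcal Q_C^{[\Lambda]}$ by $:\!\varphi^C\!:$. By Proposition 1 with $D=0$, we may also replace $\langle\cdot\rangle$ by the Gaussian expectation.

- If $d=3$, the terms containing $F$ are negligible, and we obtain $\delta^B_C$.
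- If $d=2$, each Gaussian contraction costs $\Lambda^{-1}\log\Lambda$. We are left with $\mathcal N_BW_{w_1}\cdots W_{w_n}\varphi^C$ at $\varphi=0$. For $n_C\ge n_B$ this is again $\delta^B_C$, because in a term containing $F$ the monomial is differentiated fewer than $n_C$ times.

So the new diagonal block is unitriangular up to $O(\Lambda^{-1/2+\delta})$, with entries $O(\Lambda^\delta)$. The other entries of the new rows are $O(\Lambda^{-1/2+\delta})$, and the old rows do not depend on $\Lambda$. Hence $\det\mathsf M_D\to\det\mathsf M_{D-1/2}$, uniformly in $g$. ∎

Starting from $\mathsf M_0=1$, this proves Theorem 1(a). For the BPHZ scheme at $g=0$, the $\mathcal Q_C$ are the Wick monomials and $\omega^B(\mathcal Q_C(0))=\delta^B_C$. Continuity in $g$ then gives Theorem 1(b).

## 3 Derivation of the deformation formula

### 3.1 Variation of Schwinger functions with the coupling

For a product $X$ of fields, let $X_{i\to C}$ be the product with the $i$-th label replaced by $C$.

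**Proposition 3.** *Fix finitely many products $X=\prod_i\mathcal Q_{A_i}(x_i)$. There are compactly supported functions $e^C_A(y;g)$, $[C]\le[A]$, such that for each of these products and each $Y\in\mathcal Y$, the function $\langle XY\rangle$ is $C^1$ in $g$ and*
$$\partial_g\langle XY\rangle=-\int dy\,\Big\langle\Big[\mathfrak L(y)X-\sum_i\sum_{[C]\le[A_i]}e^C_{A_i}(y-x_i)X_{i\to C}\Big]Y\Big\rangle.\tag{19}$$
*The $e^C_A$ are bounded by a power of $1/|y|$. Near $x_i$ the integrand is $\lesssim\|Y\|_2|y-x_i|^{-13/8}$. The integral converges absolutely.*

*Proof.* Add the single fields $\mathcal Q_{A_i}(0)$ to the list, and choose $K$ large and $\eta$ small for the whole list. As a provisional $e_A^C(y)$, take the coefficients that Corollary 1 gives for $I(y)\mathcal Q_A(0)$, with $D=[A]$ and $\delta=\frac18$, for $|y|$ below a fixed small radius. Set $e_A^C=0$ otherwise.

The bound near $x_i$ is then (15), and it is integrable because $d\ge2$. Bound 4 gives decay at infinity. So the right side of (19), which we call $\mathcal J(X,Y)$, converges absolutely and is continuous in $g$.

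By Lemma 1,
$$\partial_g\langle X^{[\Lambda]}Y\rangle=\langle(\partial_gX^{[\Lambda]})Y\rangle-\int dy\,\langle X^{[\Lambda]}Y\,\mathfrak L(y)\rangle.$$
Put $\rho=\Lambda^{-1+\eta}$ and let $\Lambda\to\infty$. All errors below are uniform in $g$.

*The region $|y|\ge\Lambda$.* Its contribution tends to zero, by (12) with $\Lambda'=|y|$ and Bound 4(i). So does the integral of $\langle\mathfrak L(y)XY\rangle$ over this region.

*The region $|y|<\Lambda$.* By (12), we may replace $\mathfrak L(y)$ by $I^{[\Lambda]}(y)-\langle I\rangle$ at the cost of $o(1)$. Outside the balls $|y-x_i|<\rho$, the integrand is then $\langle\mathfrak L(y)XY\rangle+O(\Lambda^{-t})$ by (11).

*The balls.* The constant $\langle I\rangle$ contributes $O(\rho^d)$. Combine the rest of the $i$-th ball with the $i$-th term of $\partial_gX^{[\Lambda]}$. The result is obtained by replacing the $i$-th factor of $X^{[\Lambda]}$ with the polynomial
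$$P_i=\partial_g\mathcal Q^{[\Lambda]}_{A_i}-\mathcal Q_{A_i}^{[\Lambda]}\int_{|y|<\rho}I^{[\Lambda]}(y)\,dy,\qquad\|P_i\|_{\Lambda,s}\lesssim\Lambda^{[A_i]+\delta}(\Lambda\rho)^{s+d}.$$
By Proposition 1 with $D=[A_i]$, this term equals $\sum_Cc^C_{A_i}(\Lambda)\langle X_{i\to C}Y\rangle+o(1)$ when $\eta$ is small.

Collecting terms, we find
$$\partial_g\langle X^{[\Lambda]}Y\rangle=\mathcal J(X,Y)+\sum_{i,C}\zeta^C_{A_i}(\Lambda)\langle X_{i\to C}Y\rangle+o(1),\qquad\zeta^C_A(\Lambda)=c^C_A(\Lambda)-\int_{|y|>\rho}e^C_A\,dy.\tag{20}$$

It remains to show that $\zeta$ converges. Each $\zeta^C_A(\Lambda)$ is a polynomial in $g$ of degree bounded independently of $\Lambda$. Apply (20) to $X=\mathcal Q_A(0)$ and to the $Y^B$, $[B]\le[A]$, of Proposition 2. Integrate from $0$ to $g$. The left side converges uniformly by (11), and therefore so does
$$\int_0^g\mathsf M_{[A]}(g')\,\zeta_A(\Lambda;g')\,dg'.$$
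Since $\mathsf M_{[A]}$ is invertible, this expression is an injective linear function of $\zeta_A$ on a finite-dimensional space. Hence $\zeta_A(\Lambda)$ converges.

The derivatives in (20) thus converge uniformly, and $\langle XY\rangle$ is $C^1$. Finally, add $\zeta^C_A(\infty)\vartheta(y)$ to $e^C_A$, where $\vartheta$ is a fixed bump function of integral one. This gives (19). ∎

### 3.2 Variation of OPE coefficients with the coupling

*Proof of Theorem 1.* Parts (a) and (b) were proved in Section 2.6. We first show that every scheme satisfies
$$\partial_g\omega^B(X)=-\int dy\Big[\omega^B(\mathfrak L(y)X)-\sum_i\sum_{[C]\le[A_i]}e^C_{A_i}(y-x_i)\,\omega^B(X_{i\to C})-\sum_{[C]<[B]}\tau^B_C(y)\,\omega^C(X)\Big],\tag{21}$$
with an absolutely convergent integral and with $\tau$ independent of $X$. For a local scheme this is (19), with $\tau=0$.

For the BPHZ scheme, (19), Lemma 1 and $\langle\mathfrak L\rangle=0$ give
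$$\partial_g\langle X;\psi(z_1);\dots;\psi(z_n)\rangle=-\int dy\Big[\langle X;\mathfrak L(y);\psi(z_1);\dots\rangle-\sum_{i,C}e^C_{A_i}(y-x_i)\langle X_{i\to C};\psi(z_1);\dots\rangle\Big].$$
Away from the $x_i$, the integrand decays rapidly in $(y,z)$ by Bound 4. Near $x_i$ it is $\lesssim|y-x_i|^{-13/8}$ and also $\lesssim|y-x_i|^{-c}(1+|z|)^{-t}$. Hence it is $\lesssim|y-x_i|^{-7/4}(1+|z|)^{-t}$. We may therefore integrate as in (16) and use Fubini's theorem. By the Leibniz rule for the generating series, the first term becomes
$$\omega^B(\mathfrak L(y)X)-\sum_{\varphi^C\varphi^{C'}=\varphi^B}\omega^C(X)\,\omega^{C'}(\mathfrak L(y)).$$
The term with $C'=\mathbb 1$ vanishes, and all others have $[C]<[B]$. This proves (21).

In particular the matrices $\mathsf M_E$ are $C^1$ in $g$. So are the passages from $\mathcal Q$ to $\mathcal O$ and from $\omega$ to $\sigma$. The first passage does not raise dimensions. Its $g$-derivative, multiplied by $\vartheta$, can be absorbed in $e$. The second passage is the identity plus terms of strictly lower dimension. Its $g$-derivative can be absorbed in $\tau$ in the same way. Thus (21) holds, with new functions $e$ and $\tau$, for $\sigma^B$ and products of the $\mathcal O_A$.

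We choose the list in Proposition 3 to contain all the single fields that occur. Apply (21) to $X=\mathcal O_A(0)$. The left side vanishes, because $\sigma^B(\mathcal O_A(0))=\delta^B_A$. We obtain
$$\begin{aligned}\int dy\,\big[\mathcal C^B_{\mathfrak LA}(y,0)-e^B_A(y)\big]&=0\qquad([B]\le[A]),\\\int dy\,\big[\mathcal C^B_{\mathfrak LA}(y,0)-\tau^B_A(y)\big]&=0\qquad([B]>[A]),\end{aligned}\tag{22}$$
with absolutely convergent integrals.

Now take $X=\prod_i\mathcal O_{A_i}(x_i)$ with $x_N=0$. By (22), in (21) we may replace $e^C_{A_i}(y-x_i)$ by $\mathcal C^C_{\mathfrak LA_i}(y,x_i)$, and $\tau^B_C(y)$ by $\mathcal C^B_{\mathfrak LC}(y,0)$. This affects neither the value of the integral nor its absolute convergence. The result is (2). ∎

## 4 The initial value problem

The proofs of (2) and (3) used only regularity and the fact that each $\omega^B$ obeys (15) and (21). We construct a further functional with the latter two properties that vanishes at $g=0$.

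*Proof of Theorem 3.* On the torus put $q=\ell^{-d/2}\int\phi\,dx$ and $\Psi_g(h)=\log\langle e^{hq}\rangle$. The Gaussian inequality (Appendix B) and Bound 2 give $\Psi_g(h)\lesssim h^2$. So $e^{hq}$ is an $L^2$ limit of polynomials, uniformly in $g$, and (15) and (19) hold for $Y=e^{hq}$.

By the GHS inequality [10, §4.3], $\Psi_g'$ is concave for $h\ge0$. Hence $\Psi_g(h)/h^2$ is non-increasing there. We have $\Psi_0=h^2/2$, and Lemma 1 gives
$$\partial_g\Psi_g(h)|_{g=0}=-\ell^{-d}h^4/24+O(h^2).$$
So there are $h_0,g_1>0$ with $\Psi_g(h_0)<h_0^2/2$ for $0<g\le g_1$. It follows that $Z_g(h)=e^{\Psi_g(h)-h^2/2}$ is bounded on $[0,g_1]\times\mathbb R$. For each $g>0$ in this interval it has Gaussian decay in $h$.

Consider the measure tilted by $e^{hq}$. The tilt is $\mathcal F_2$-measurable, so it changes no conditional expectation in Appendix B. The infrared bound remains true in a constant external field. In the tilted measure $\|q\|_m\lesssim1+|h|$, because $q$ is sub-Gaussian and $\mathbb Ee^{hq}\ge1$. Hence $\|\varphi_\Lambda(x)\|_m\lesssim\Lambda^{1/2}$ for $\Lambda\ge\Lambda_*+h^2$.

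The estimate of $R^\Lambda$ and Bound 3 therefore hold above this scale, with constants independent of $h$. Consequently, tilted expectations of products of fields, and the constants in (15), grow at most polynomially in $h$, uniformly in $g$. (If $1/\epsilon$ lies below this scale, estimate each term of (15) separately.)

Let $\varkappa$ be a real odd Schwartz function whose Fourier transform vanishes near $0$. Define
$$\chi(X)=\int dh\,\varkappa(h)\,e^{-h^2/2}\langle Xe^{hq}\rangle.$$
By the preceding bounds, $\chi$ obeys (15), and (21) with $\tau=0$, on $[0,g_1]$. It vanishes on even products. At $g=0$ the function $e^{-h^2/2}\langle Xe^{hq}\rangle$ is a polynomial in $h$, so $\chi=0$ there.

Direct substitution in (7) and Bound 1(ii) show that $\mathcal Q^\Lambda_\varphi=\varphi-(\Gamma-\Gamma^\Lambda)F^\Lambda$. By translation invariance,
$$\chi(\mathcal Q_\varphi(0))=\ell^{-d/2}\int dh\,\varkappa(h)\,Z_g(h)\Psi_g'(h).$$
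At $g=g_1$ the function $Z_g\Psi'_g$ is odd, integrable and non-zero. We may therefore choose $\varkappa$ so that this integral is non-zero at $g_1$.

Take $\omega^{\mathbb 1}$ and $\omega^\varphi$ from Proposition 2. Form a second system by replacing $\omega^\varphi$ with $\omega^\varphi+\lambda\chi$, where $\lambda\ne0$ is small. By Proposition 2, both systems can be continued with the same $Y^B$, $[B]\ge1$, so as to be regular in all dimensions on $[0,g_1]$.

Both resulting families satisfy (2) and (3), and they agree at $g=0$. By parity they have the same even fields, so $\mathfrak L$ has the same expansion in both. However,
$$\mathcal C^{\mathbb 1}_{\varphi\varphi}(x,0)=\langle\mathcal Q_\varphi(x)\mathcal Q_\varphi(0)\rangle\big/\omega^\varphi(\mathcal Q_\varphi(0))^2.$$
The numerator is non-zero at a fixed $x$ if $g_1$ is small, by continuity from $g=0$. So this coefficient differs between the two families at $g_1$. ∎

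## 5 Conclusions and outlook

The formula of Holland and Hollands is an exact identity in $\varphi^4_2$ and $\varphi^4_3$. It has solutions on arbitrarily long coupling intervals on a torus, and throughout the massive phase on $\mathbb R^d$. These solutions give the OPE in every state. Theorem 3 shows that a definition of the theory through this equation needs a selection principle in addition to the initial values.

Several questions remain. If the BPHZ matrices $\mathsf M_D$ are analytic in $g$ in the massive phase, that scheme is regular in all dimensions outside a countable set of couplings. It would also be interesting to decide whether (1) converges at finite coupling, and whether Borel summability selects a solution of (2).

## A Bounds on formal insertions

*Proof of Bound 1.* The two operations in (7) have the kernels
$$(\Delta_\Lambda P)^{(n)}(p)=\binom{n+2}2\int_q\dot\Gamma^\Lambda(q)P^{(n+2)}(q,-q,p),$$
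$$(\nabla P,\dot\Gamma^\Lambda F)^{(n)}(p)=\operatorname{Sym}\sum_{n_1+n_2=n+1}n_1P^{(n_1)}(q,p_1,\dots,p_{n_1-1})\,\dot\Gamma^\Lambda(q)\,F^{(n_2)}(p_{n_1},\dots,p_n).$$
In the second formula $q=p_{n_1}+\dots+p_n$. The function $\dot\Gamma^\Lambda=-2\Lambda^{-3}k'(\Omega/\Lambda^2)$ is supported in $|q|\le2\Lambda$ modulo periods, and $|\partial^w\dot\Gamma^\Lambda|\lesssim\Lambda^{-3-|w|}$. Since $d\le3$,
$$\|\Delta_\Lambda P\|_{\Lambda,s}\lesssim\Lambda^{-1}\|P\|_{\Lambda,s},\qquad\|(\nabla P,\dot\Gamma^\Lambda F)\|_{\Lambda,s}\lesssim\Lambda^{-7/2}\|P\|_{\Lambda,s}\|F\|_{\Lambda,s}.\tag{23}$$
For $s\ge E+1$, Taylor's formula gives
$$\begin{aligned}\|T_EP\|_{\Lambda,s}&\lesssim(\Lambda/\Lambda')^E\|P\|_{\Lambda',s}&&(\Lambda\ge\Lambda'),\\\|(1-T_E)P\|_{\Lambda,s}&\lesssim(\Lambda/\Lambda')^{E+1/2}\|P\|_{\Lambda',s}&&(\Lambda\le\Lambda').\end{aligned}\tag{24}$$
Let $S_r$ be the right side of (7) at order $r$, and put $T=T_{D-r}$. Then
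$$G_r^\Lambda=TG_r^1+\int_1^\Lambda TS_r\,d\Lambda'+(1-T)G_r^{\Lambda_1}-\int_\Lambda^{\Lambda_1}(1-T)S_r\,d\Lambda'.\tag{25}$$

*Part (iii).* Induct upwards in $r$ and, for fixed $r$, downwards in the degree. Suppose that the $F_j$ with $j\le r$ obey the bound in (i). By (23), the component of $S_r$ in question is at most a constant times $\Lambda^{\beta-r-1+\delta}$ times the maximum in (8). Insert this in (25) and use (24). The first integral is dominated by its upper limit, since $\beta>D$. The second is dominated by its lower limit, since $\beta+\delta<D+\frac12$. This gives (8).

*Part (i).* Apply (iii) to $F/g$ with $D=\frac32$, and to $I$ with $D=2$. Take $\beta=D+\delta$. The argument is not circular, because order $r$ of $F/g$ uses only $F_1,\dots,F_r$. The data at $\Lambda_0$ are annihilated by $1-T$, so only the data at $\Lambda=1$ need to be checked.

Put $u(\varphi)=\varphi^4/24+b\varphi^2/2$. At order zero the data are $u'$ for $F/g$, and $u$ plus a constant for $I$. At order one only constant fields $\varphi$ matter. For these, Wick's theorem gives
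$$I^1_1=\nu_2\varphi^2-\sum_{j=1}^3\frac1{j!}u^{(j)}(\varphi)^2\int\Gamma(x)^jdx+\text{const},\qquad F_2^1=\tfrac12\partial_\varphi I_1^1.$$
The term $j=3$ cancels $\nu_2\varphi^2$. The other integrals converge as $a\to0$. The only further data are the constant terms of $I$ at orders $r\le2$. We set them to zero by the choice of the constant in $I^{\Lambda_0}$, which enters no other kernel.

This proves the uniform bounds. Convergence as $a\to0$ follows by the same induction, using dominated convergence in (25).

*Part (ii).* Define $\mathcal Q_A$ recursively by (25), with $D=[A]$, $\Lambda_1=\infty$, and the third term omitted. The estimates above apply. Uniqueness follows from (8) with $\beta=D+\frac14$ and $\Lambda_1\to\infty$. Finally, the data $T_{2-r}I_r^1$ can be matched, in order of increasing $r+[C]$, by a combination of the $g^r\mathcal Q_C$. The same uniqueness argument shows that this combination equals $I$. ∎

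## B Bounds at finite coupling

We use three classical facts about the lattice measures.

- **Infrared bound** [24]. If $\int v=0$, then $\mathbb Ee^{\phi(v)}\le\exp\frac12(v,(\Omega-1)^{-1}v)$. This holds for any single-site potential.
- **Griffiths and Gaussian inequalities** [10, 25]. The moment $\mathbb E\,\phi_{x_1}\cdots\phi_{x_{2n}}$ is non-negative and is at most the sum over pairings of products of $S_2$.
- **Lebowitz inequality** [10, §4.3]. Let $\phi_\alpha,\phi_\gamma$ be the products of the field over two lists of even length. Then $0\le\mathbb E[\phi_\alpha;\phi_\gamma]\le\sum\mathbb E[\phi_{\alpha_1}\phi_{\gamma_1}]\,\mathbb E[\phi_{\alpha_2}\phi_{\gamma_2}]$. The sum runs over splittings of both lists into parts of odd length.

### B.1 Preliminaries

Multiply each argument of $P^{(n)}$ by a smooth cutoff at scale $\Lambda$ that equals one on $\operatorname{supp}k_\Lambda$ and is supported in $|p|\le2\Lambda$ modulo periods. This does not change $P(x;\varphi_\Lambda)$. For $s\ge nt$, the resulting position space kernel satisfies
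$$|\check P^{(n)}(y)|\lesssim\Lambda^{-n/2}\|P\|_{\Lambda,s}\prod_j\Lambda^d(1+\Lambda|y_j|)^{-t}.\tag{26}$$
Suppose that $\|\varphi_\Lambda(y)\|_m\lesssim\Lambda^{1/2+\kappa}$ for all $m$, with $\kappa\ge0$. Then Hölder's inequality gives
$$\begin{aligned}\|P(x;\varphi_\Lambda)\|_m&\lesssim\Lambda^{\kappa\deg P}\|P\|_{\Lambda,s},\\\|\nabla_zP(x;\varphi_\Lambda)\|_m&\lesssim\Lambda^{\kappa(\deg P-1)-1/2}\|P\|_{\Lambda,s}\,\Lambda^d(1+\Lambda|z-x|)^{-t}.\end{aligned}\tag{27}$$

Let $X^\Lambda$ be a polynomial function of $\varphi_\Lambda$ that is $C^1$ in $\Lambda$. In the Gaussian measure, both the covariance of $\varphi_\Lambda$ and its covariance with $\phi$ equal $\Gamma^\Lambda$. Gaussian interpolation therefore yields
$$\mathbb E[X^{\Lambda_2}|\mathcal F_{\Lambda_1}]-X^{\Lambda_1}=\int_{\Lambda_1}^{\Lambda_2}\mathbb E\big[\mathcal AX^\Lambda-(\nabla X^\Lambda,\dot\Gamma^\Lambda R^\Lambda)\,\big|\,\mathcal F_{\Lambda_1}\big]\,d\Lambda,\tag{28}$$
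where
$$\mathcal AX=(\partial_\Lambda+\Delta^{\rm tor}_\Lambda)X-(\nabla X,\dot\Gamma^\Lambda F^{[\Lambda]}).$$
Here $\Delta_\Lambda^{\rm tor}$ contains the loop sum of the torus. For a formal insertion, (7) gives
$$\mathcal AG^{[\Lambda]}=-\sum_{r,j\le K<r+j}g^{r+j}(\nabla G_r,\dot\Gamma^\Lambda F_j)+(\Delta_\Lambda^{\rm tor}-\Delta_\Lambda)G^{[\Lambda]}.\tag{29}$$
By Poisson summation, the last term has norm $\lesssim\Lambda^{-t}\|G^{[\Lambda]}\|_{\Lambda,s+t}$.

### B.2 Proof of Bound 2

Put $\mathfrak s=\|\psi(0)\|_2$. The Gaussian inequality gives $\|\psi(x)\|_m\lesssim\mathfrak s$. For $\Lambda\ge2$, the infrared bound and (5) give
$$\|\varphi_\Lambda(x)-\psi(x)\|_m\lesssim\Lambda^{1/2},\qquad\|\psi(x)-\psi(0)\|_m\lesssim|x|.\tag{30}$$
Let $\Lambda\ge\max(2,\mathfrak s^{3/2})$. Then (27) applies with $\kappa=\frac16$ and with constants independent of $\mathfrak s$. By Bound 1, (23) and (29),
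$$\|F_j^\Lambda(x;\varphi_\Lambda)\|_m\lesssim\Lambda^{8/3-2j/3+\delta},\qquad\|\mathcal AF^{[\Lambda]}(x)\|_m\lesssim\Lambda^{1-2K/3+\delta},\tag{31}$$
and
$$\|\nabla_zF^{[\Lambda]}(x)\|_m\lesssim v(z):=\Lambda^{4/3+\delta}\Lambda^d(1+\Lambda|z-x|)^{-d-1}.$$

*Step 1: a crude bound.* Gaussian integration by parts gives
$$\mathbb E[\phi-\varphi_\Lambda|\mathcal F_\Lambda]=-(1-k_\Lambda)\Gamma\,\mathbb E[U'(\phi)|\mathcal F_\Lambda].$$
Apply the multiplier $\dot k_\Lambda/(1-k_\Lambda)$, defined as zero where $k_\Lambda=1$. By (5),
$$\dot\Gamma^\Lambda\,\mathbb E[U'(\phi)|\mathcal F_\Lambda]=-\mathbb E\Big[\dot k_\Lambda\phi-\frac{\dot k_\Lambda}{1-k_\Lambda}\xi_\Lambda\,\Big|\,\mathcal F_\Lambda\Big].$$
The first term is $O(\Lambda^{-1/2})$ in $L^m$ by the infrared bound. The second is Gaussian with spectral density $\dot k_\Lambda^2k_\Lambda\Gamma/(1-k_\Lambda)$. Since $1-k$ is non-negative with bounded second derivative, $k'^2\lesssim1-k$. So the second term is also $O(\Lambda^{-1/2})$. Together with (31), this gives $\|\dot\Gamma^\Lambda R^\Lambda(z)\|_m\lesssim1$ for all $m$.

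*Step 2: the remainder.* Fix $m$ and put $\mathfrak r(\Lambda)=\sup_x\|R^\Lambda(x)\|_m$. This is bounded on each lattice. Since $F^{[\Lambda_0]}=U'$, the left side of (28) for $X=F^{[\Lambda]}(x)$ and $\Lambda_2=\Lambda_0$ is $R^{\Lambda_1}(x)$.

In the term containing $R$, split according to whether $|\nabla_zF^{[\Lambda]}(x)|\le\Lambda^{1/3}v(z)$. On this event use $\|\dot\Gamma^\Lambda R^\Lambda(z)\|_m\lesssim\Lambda^{-3}\mathfrak r(\Lambda)$. The complement has probability $O(\Lambda^{-t})$ by Chebyshev's inequality. There use Step 1 and Hölder's inequality. With (31), this gives
$$\mathfrak r(\Lambda)\lesssim\Lambda^{2-K/2}+\int_\Lambda^{\Lambda_0}\Lambda'^{-4/3+\delta}\,\mathfrak r(\Lambda')\,d\Lambda'.$$
The kernel is integrable at infinity. Gronwall's inequality yields $\mathfrak r(\Lambda)\lesssim\Lambda^{2-K/2}$.

*Step 3: $\mathfrak s$ is bounded.* We may assume $\mathfrak s\ge2$. Integration by parts gives
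$$\mathbb E[\psi(0)\,\phi(\Omega f)]+\mathbb E[\psi(0)\,(f,U'(\phi))]=(f,f)\lesssim1.$$
The first term is at least $\mathfrak s^2$, because $\Omega\ge1$. In the second, condition on $\mathcal F_\Lambda$ with $\Lambda=\min(\mathfrak s^{3/2},\Lambda_0)$, and take $K=6$. The remainder $R^\Lambda$ contributes $O(1)$: either Step 2 applies, or $\Lambda=\Lambda_0$ and $R^\Lambda=0$.

We have $F_1^\Lambda=\varphi^3/6+O(\Lambda)\varphi$. By (30), in every $L^m$,
$$(f,F_1^\Lambda)=\psi(0)^3/6+O(\mathfrak s^{11/4}).$$
The higher orders $\sum_{j\ge2}g^jF_j$ are $O(g\,\mathfrak s^{5/2})$. This follows from (31) if $\Lambda=\mathfrak s^{3/2}$, and from $|\nu_2|\lesssim\Lambda_0$ if $\Lambda=\Lambda_0$. Since $\mathbb E\psi(0)^4\ge\mathfrak s^4$, we conclude that
$$\mathfrak s^2+\tfrac g6\,\mathfrak s^4\le c+c\,g\,\mathfrak s^{15/4}.$$
Hence $\mathfrak s\lesssim1$, uniformly in $a$, $\ell$ and $g\le g_*$.

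Now (30) gives $\|\varphi_\Lambda(x)\|_m\lesssim\Lambda^{1/2}$. Step 2 applies above a fixed scale $\Lambda_*$, and (27) holds with $\kappa=0$. ∎

### B.3 Proof of Bound 3

Use (28) for the product. Then $\mathcal AX^{[\Lambda]}$ is a sum of terms in which either one factor is replaced by $\mathcal AG_i^{[\Lambda]}$, or two factors are replaced by $(\nabla G_i^{[\Lambda]},\dot\Gamma^\Lambda\nabla G_j^{[\Lambda]})$. We use (27) with $\kappa=0$.

- By (23) and (29), $\mathcal AG_i^{[\Lambda]}$ is $O(h_i\Lambda^{\beta_i-1-K/2})$ in every $L^m$.
- By (9), the same bound holds for $(\nabla G_i^{[\Lambda]},\dot\Gamma^\Lambda R^\Lambda)$.
- Since $|\dot\Gamma^\Lambda(z)|\lesssim\Lambda^{d-3}(1+\Lambda|z|)^{-t}$, the cross terms are $O(h_ih_j\Lambda^{\beta_i+\beta_j-1}(\Lambda\varrho)^{-t})$.

Hölder's inequality gives (10).

For insertions with $a=0$, evaluate them on the trigonometric interpolation of $\varphi_\Lambda$ on a lattice of small spacing. Then (29) acquires a further term, caused by the differences between the lattice and continuum versions of $\dot\Gamma$ and $F$. By Bound 1(i) this term tends to zero with $a$, uniformly on $[\Lambda_1,\Lambda_2]$. ∎

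### B.4 Proof of Bound 4

*Part (i).* By the Gaussian and Lebowitz inequalities, the covariance of two monomials in $\phi$ is bounded by a constant times the sum over those pairings that join them. By (5) and Wick's theorem for $\xi$, the same is true for monomials in the $\varphi_{\Lambda_j}$. The weight of a pair is now
$$|\check k_{\Lambda_i}|*S_2*|\check k_{\Lambda_j}|+|\operatorname{Cov}(\xi_{\Lambda_i},\xi_{\Lambda_j})|.$$
By (M), this weight is $\lesssim\Lambda^d(1+|y|)^{-t}$. Integrating against the kernels (26) proves (i).

*Part (ii).* Replace the reference fields by their approximations at a scale $\Lambda\ge\varrho^{-2}$, with $K$ fixed so that (11) holds with exponent one. By (i), the covariance is
$$\lesssim\varrho^{-c}\Lambda^{-1}+\Lambda^c(1+L)^{-t}.$$
Choose $\Lambda$ proportional to $\varrho^{-2}(1+L)^{t/(c+1)}$. This gives the claim with new values of $c$ and $t$.

Finally, a configuration of diameter $L$ splits into two groups at a distance comparable to $L$. A cumulant vanishes when all moments factorize between the two groups. It is therefore a sum of products of moments, each product containing one covariance between the groups. ∎

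## References

1. K. G. Wilson, Phys. Rev. 179 (1969) 1499.
2. W. Zimmermann, Ann. Phys. 77 (1973) 570.
3. J. Holland, S. Hollands, *Recursive construction of operator product expansion coefficients*, arXiv:1401.3144.
4. J. Holland, S. Hollands, *Associativity of the operator product expansion*, arXiv:1507.07730.
5. M. B. Fröb, J. Holland, J. Math. Phys. 57 (2016) 122301.
6. M. B. Fröb, JHEP 02 (2021) 195.
7. M. G. Klehfoth, R. M. Wald, Commun. Math. Phys. 403 (2023) 181.
8. S. Hollands, R. M. Wald, *The operator product expansion in quantum field theory*, arXiv:2312.01096.
9. M. Aizenman, H. Duminil-Copin, Ann. of Math. 194 (2021) 163.
10. J. Glimm, A. Jaffe, *Quantum Physics*, 2nd ed., Springer, 1987.
11. J. Feldman, K. Osterwalder, Ann. Phys. 97 (1976) 80.
12. D. Brydges, J. Fröhlich, A. Sokal, Commun. Math. Phys. 91 (1983) 141.
13. M. Gubinelli, M. Hofmanová, *A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory*, arXiv:1810.01700.
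14. D. Brydges, J. Dimock, T. Hurd, Commun. Math. Phys. 172 (1995) 143.
15. H. Shen, R. Zhu, X. Zhu, *An SPDE approach to perturbation theory of $\Phi^4_2$: asymptoticity and short distance behavior*, arXiv:2108.11312.
16. A. Karrila, T. Virtanen, C. Webb, *Operator product expansions of derivative fields in the sine-Gordon model*, arXiv:2503.21326.
17. H. Bostelmann, J. Math. Phys. 46 (2005) 082304.
18. M. Gubinelli, P. Paulovics, *Composite local observables of sine-Gordon via stochastic analysis*, arXiv:2611.14296.
19. J. Polchinski, Nucl. Phys. B 231 (1984) 269.
20. G. Keller, C. Kopper, Commun. Math. Phys. 148 (1992) 445; 153 (1993) 245.
21. P. Duch, *Flow equation approach to singular stochastic PDEs*, arXiv:2109.11380.
22. M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*, arXiv:2401.13648.
23. R. Bauerschmidt, T. Bodineau, B. Dagallier, *Stochastic dynamics and the Polchinski equation: an introduction*, arXiv:2307.07619.
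24. J. Fröhlich, B. Simon, T. Spencer, Commun. Math. Phys. 50 (1976) 79.
25. C. M. Newman, Z. Wahrsch. Verw. Gebiete 33 (1975) 75.
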